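\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{theor}{Theorem}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{re}{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\CH}{CH}
\def\KK{{\mathbb K}}
\def\LL{{\mathbb L}}
\def\FF{{\mathbb F}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\GG{{\mathbb G}}
\def\VV{{\mathbb V}}
\def\AF{{\mathbb A}}
\def\tP{\widetilde{\mathbb P}}
\def\quot{/\!\!/}

\begin{document}
\title{On rigidity of general arrangement varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
General arrangement varieties are defined by linear equations in monomials with disjoint sets of variables. In complexity one they are trinomial varieties. Over an arbitrary field of characteristic zero we prove a criterion of rigidity for all such varieties of complexity at most three, and for all such varieties given by at most two equations. Over an algebraically closed field the criterion is numerical, and it also holds for any number of equations with Vandermonde coefficients. We show that already for three equations and complexity four rigidity depends on the coefficients. The main tool is the following result. If a nonrigid affine complete intersection of codimension $k$ has a unique singular point, at which all its equations are singular, then every nontrivial linear combination of their quadratic parts has Witt index at least $k$.
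\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be a field of characteristic zero, not necessarily algebraically closed. Actions of the additive group on an affine variety $X$ over $\KK$ correspond to {\it locally nilpotent derivations} (LNDs) of $\KK[X]$, that is, to derivations $\partial$ such that each function is killed by a power of $\partial$. If zero is the only LND, then $X$ is said to be {\it rigid}.

We study rigidity of the varieties given by systems of $k\geq 1$ equations
\begin{equation}\label{main}
a_1T_1^{l_1}+\ldots+a_rT_r^{l_r}=b,\qquad T_i^{l_i}=T_{i1}^{l_{i1}}\ldots T_{in_i}^{l_{in_i}},\qquad r\geq k+2.
\end{equation}
Here $n_i,l_{ij}\geq 1$, the vectors $a_1,\ldots,a_r,b$ lie in $\KK^k$, and any $k$ of the $a_i$ are linearly independent. For $b=0$ such varieties occur in \cite{HHW} as total coordinate spaces of {\it general arrangement varieties} of complexity $r-k-1$. We use this name for the affine varieties (\ref{main}) themselves. The case $b=0$, $r=k+2$ is that of trinomial varieties of Type~2.

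Earlier criteria concern algebraically closed fields. Arzhantsev \cite{Ar} found the rigid factorial trinomial hypersurfaces. Gaifullin \cite[Theorems~2 and~3]{G} treated all trinomial hypersurfaces, factorial trinomial varieties, and trinomial varieties of Type~1, which have $r=k+1$ and are not considered here. Evdokimova, Gaifullin and Shafarevich \cite{EGS} finished complexity one. In higher complexity the simplest varieties (\ref{main}) are the Pham--Brieskorn hypersurfaces $\VV(x_1^{l_1}+\ldots+x_r^{l_r})$. A criterion for them was conjectured in \cite{KZ,FZ}. It was proved for $r=3$ in \cite{KZ}, and for $r=4$ by Chitayat and Dubouloz \cite{CD}, who built on the work of Cheltsov, Park and Won \cite{CPW}; see the survey \cite{Ch}.

Call a monomial {\it linear} if one of its exponents is $1$, and {\it quadratic} if all its exponents are even and one of them is $2$. Eliminating the linear monomials from (\ref{main}) leaves $\kappa\geq 0$ equations. In these equations keep only the quadratic monomials, and replace each of them by the square of a new variable. This gives $\kappa$ quadratic forms in $m$ variables, where $m$ is the number of quadratic monomials. Our main result is as follows, see Theorem~\ref{crit}.
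\begin{quote}
{\it Let $\kappa\leq 2$ or $r\leq k+4$. Then the variety {\rm(\ref{main})} is not rigid if and only if these forms vanish on a common $\kappa$-dimensional subspace of $\KK^m$.}
\end{quote}
Over an algebraically closed field the condition becomes
\begin{equation}\label{num}
m\geq 3\kappa-1.
\end{equation}
For $r=k+2$ and $b=0$ we recover the criteria of \cite{G} and \cite{EGS}, and the case $k=1$ contains the conjecture on Pham--Brieskorn hypersurfaces.

For arbitrary $k$ and $r$ we show that (\ref{num}) is necessary for nonrigidity. Over an algebraically closed field it is sufficient if the $a_i$ are the columns of a Vandermonde matrix, while $m>\kappa(\kappa+3)/2$ is sufficient for all coefficients, see Theorem~\ref{closed}. One could hope that (\ref{num}) is a criterion in general. We disprove this for every $\kappa\geq 3$ in Proposition~\ref{dep}. So no criterion in terms of the exponents alone covers three equations or complexity four. We do not obtain a complete answer in the range $\kappa\geq 3$, $3\kappa-1\leq m\leq\kappa(\kappa+3)/2$.

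All our rigidity statements come from Theorem~\ref{witt} on isolated singularities. The idea of its proof is that a general point lies on exactly one orbit of a $\GG_a$-action. We show that this count survives, as the degree of a cycle, under deformations of the singularity. It produces a point of odd degree on a quadric, so the singularity cannot be deformed to a cone over an anisotropic quadric. The proof uses twisted stable maps \cite{AV}, the idea of imposing tangency conditions by root stacks \cite{Ca,ACW}, obstruction theories \cite{BF}, and Jouanolou's device \cite{Jo}. The passage to one variable in each monomial and back follows~\cite{G}.

\section{Derivations and quadratic forms}

Let $B$ be a finitely generated $\KK$-domain with a nonzero LND $\partial$. We use the following facts, see \cite[Chapter~1]{Fr}.
\begin{itemize}
\item[(D1)] There is a nonzero $a\in\Ker\partial$ such that $B_a$ is a polynomial ring in one variable over $(\Ker\partial)_a$.
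\item[(D2)] If $h$ divides $\partial(h)$, then $\partial(h)=0$.
\item[(D3)] If $B$ is $\ZZ^n$-graded, then it has a nonzero homogeneous LND. If $B$ is filtered by giving positive weights to its generators, then the top part of $\partial$ is a nonzero LND of the associated graded algebra.
\end{itemize}

\begin{lem}\cite[Lemma~10]{G}\label{susp}
For $h\in B$ the algebra $B[y_1,\ldots,y_s]/(y_1u-h)$, where $u$ is a monomial in $y_2,\ldots,y_s$, has a nonzero LND.
\end{lem}
\begin{proof}
Take $u\partial$ on $B$, send $y_1$ to $\partial(h)$, and send $y_2,\ldots,y_s$ to zero.
\end{proof}

A quadratic form is an orthogonal sum of hyperbolic planes, an anisotropic form and a zero form. Its {\it Witt index} is the number of hyperbolic planes. We need three classical results. For the first two see \cite{Lam}; the third is due to Amer \cite{Am}.
\begin{itemize}
\item[(Q1)] If $\psi_1$ and $\psi_2$ are anisotropic over $\KK$, then $\psi_1\perp t\psi_2$ is anisotropic over $\KK(t)$. In particular, purely transcendental extensions preserve the Witt index.
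\item[(Q2)] An anisotropic form stays anisotropic over an extension of odd degree (Springer's theorem).
\item[(Q3)] If $\psi_1,\psi_2$ are forms on $\KK^m$ and $\psi_1+t\psi_2$ vanishes on a $j$-dimensional subspace of $\KK(t)^m$, then $\psi_1$ and $\psi_2$ vanish on a common $j$-dimensional subspace of $\KK^m$.
\end{itemize}

\section{Limits of orbits}\label{limits}

In this section and the next one
$$X=\Spec\KK[x_1,\ldots,x_n]/(f_1,\ldots,f_k)$$
is geometrically integral, has dimension $n-k\geq 2$, and is smooth outside the origin. The polynomials $f_s$ have no constant or linear terms. We assume that $X$ is not rigid.

By (D1) there are a morphism $\pi\colon X\to\overline Z$ to a projective variety and a smooth dense open subset $Z\subset\overline Z$ such that $U=\pi^{-1}(Z)$ is $Z\times\AF^1$. Take the closure of $X$ in $\PP^n$ and blow up subschemes of its boundary. We obtain a projective variety $\overline X\supset X$ with the following properties.
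\begin{itemize}
\item It is smooth outside the origin, and $\pi$ extends to it.
\item The boundary $D_0\cup\ldots\cup D_\ell$ is a divisor with simple normal crossings.
\item Some divisor $H=\sum h_iD_i$ with all $h_i>0$ is ample.
\end{itemize}
The generic fibre of $\pi\colon\overline X\to\overline Z$ is a regular projective curve containing $\AF^1$, so it is $\PP^1$. Shrinking $Z$, we may assume that the preimage of $Z$ in $\overline X$ is $Z\times\PP^1$, and that $D_0$ is the closure of $Z\times\{\infty\}$. Let $d$ be the degree of a fibre $\PP^1$ with respect to the hyperplane class of $\PP^n$.

Since $H$ is ample, there is $c\geq 1$ such that $|D_i\cdot\Gamma|\leq c$ for all $i$ and all effective $1$-cycles $\Gamma$ with $H\cdot\Gamma\leq h_0$. Fix an integer $\rho>2c$. Let $\mathcal Y\to\overline X$ be the stack obtained by extracting a root of order $\rho$ of every $D_i$. It is a Deligne--Mumford quotient stack with coarse space $\overline X$. It contains $X$ and is smooth outside the origin.

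The fibres of $\mathcal Y$ over $Z$, marked at infinity, are one-pointed twisted stable maps of genus zero. Let $\mathcal K$ be the connected component containing them in the stack of all such maps to $\mathcal Y$. It is a proper Deligne--Mumford stack with projective coarse space \cite[Theorem~1.4.1]{AV}, and it is a quotient stack \cite[Theorem~1.0.2]{AGOT}.

\begin{lem}\label{lines}
Let $\varphi\colon\mathcal C\to\mathcal Y$ be a geometric point of $\mathcal K$. Then $\varphi^{-1}(X)$ is a disjoint union of affine lines, and it contains neither nodes nor the marked point. On each of these lines $\varphi$ is given by polynomials of degree at most $d$, not all constant.
\end{lem}
\begin{proof}
Let $C$ be a component of the coarse curve which meets $\varphi^{-1}(X)$. Let $p_0\in C$ be the marked point if it lies on $C$, and otherwise the node leading to it. Take any other point $p\in C$. Let $\Gamma$ be the tree of components attached to $C$ at $p$; it is empty if $p$ is not a node. Let $\mu_i$ be the multiplicity at $p$ of the pullback of $D_i$ to $C$. Then $0\leq\mu_i\leq c$ and $|D_i\cdot\Gamma|\leq c$.

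Consider the pullback $\mathcal L_i$ of the tautological root of $\mathcal O(D_i)$. Its age at $p$ along $C$ is $\mu_i/\rho$ modulo $\ZZ$. This age is zero if $\Gamma$ is empty. The ages along the two branches of a node add up to an integer, and $\Gamma$ has no marked point. So, if $\Gamma$ is nonempty, the age at $p$ along $\Gamma$ is congruent to $\deg\mathcal L_i|_\Gamma=(D_i\cdot\Gamma)/\rho$. In both cases $\rho$ divides $\mu_i+D_i\cdot\Gamma$. As $\rho>2c$, this number is zero. Hence
$$\sum h_i\mu_i+H\cdot\Gamma=0.$$
Both summands are nonnegative. Therefore $p$ is mapped to $X$ and $\Gamma$ is contracted. By stability $\Gamma$ is empty.

Thus $p_0$ is the only special point of $C$, and by stability $C$ is not contracted. Since $X$ is affine, $p_0$ is mapped to the boundary. Finally, the degree of $C$ in $\PP^n$ does not exceed the degree $d$ of the whole curve.
\end{proof}

Let $M$ be the preimage of $X$ in the universal curve over $\mathcal K$. It is proper over $X$. By Lemma~\ref{lines} it is smooth and representable over $\mathcal K$, and finite over $\mathcal K\times X$. So $M$ is a quotient stack, and its coarse space embeds as a closed subscheme in $\PP^e\times X$ for some $e$.

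\begin{lem}\label{bir}
The morphism $M\to X$ is an isomorphism over $U$.
\end{lem}
\begin{proof}
Intersection numbers are constant on $\mathcal K$. So every curve in $\mathcal K$ is contracted by $\pi$ and has degree one on $D_0$. Hence the part of $\mathcal K$ over $Z$ is the product of $Z$ and the stack of one-pointed twisted stable maps of genus zero and degree one to $\mathcal P$, the projective line with a root of order $\rho$ at infinity. By stability such a map is an isomorphism on coarse curves. Its source must be stacky over $\infty$, so by representability it is the identity of $\mathcal P$. It has no nontrivial automorphisms. Its first order deformations are the invariants of the stabilizer of $\infty$ in the tangent line, and these are zero. Thus the second factor is a reduced point.
\end{proof}

Let $\tP$ be the variety of pairs consisting of a point of $\PP^e$ and a hyperplane not containing it. This variety is affine, and $\tP\to\PP^e$ is a bundle of affine spaces of dimension $e$. Put $\Delta=\Spec\KK[t]/(t^{2d+1})$, and let $J$ be the scheme of jets $\Delta\to X$. We write jets as
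$$y=y_0+y_1t+\ldots+y_{2d}t^{2d},$$
and regard $J$ as a scheme over $X$ by means of $y_0$. The group $\GG_m$ acts on $J$ by rescaling $t$. The subscript $U$ denotes restriction to $U$.

\begin{prop}\label{chart}
There are a product $G$ of general linear groups, acting on $J$ through a character, $G$-modules $W$ and $W'$, and an equivariant morphism $\sigma\colon J\times W\to W'$ whose zero scheme $N$ has the following properties.

(a) At every point of $N$ the stabilizer is finite and $(y_1,\ldots,y_d)\neq 0$.

(b) The quotient $N\quot G$ is a closed $X$-subscheme of $\tP\times X$. Over $U$ it is the pullback of $\tP$ under a morphism $U\to\PP^e$.

(c) The scheme $N_U$ is smooth over $U$ and has codimension $\dim W'$ in $J_U\times W$.
\end{prop}
\begin{proof}
{\it Step 1. The scheme $N$.} Put $\widetilde M=M\times_{\PP^e}\tP$. Its coarse space is closed in $\tP\times X$, hence affine. So quasi-coherent sheaves on $\widetilde M$ have no higher cohomology, and vector bundles on it are projective objects.

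A point of $M$ is a stable map together with a point $p$ of its source. Let $\mathcal I$ be the ideal of $p$. Let $M^\Delta\to M$ be the smooth morphism parametrizing embeddings of $\Delta$ in the curve with centre $p$. Restriction of the stable map gives a morphism $M^\Delta\to J$. On $\widetilde M$ choose a splitting of the surjection of vector bundles $\mathcal I/\mathcal I^{2d+1}\to\mathcal I/\mathcal I^2$. It turns each basis of $\mathcal I/\mathcal I^2$ into a local parameter modulo $\mathcal I^{2d+1}$, that is, into a point of $M^\Delta$.

Since $M$ is a quotient stack, some vector bundle on it has an algebraic space as its frame bundle. Let $N\to\widetilde M$ be the torsor of frames of this bundle and of $\mathcal I/\mathcal I^2$, and let $G$ be its group. By Serre's criterion $N$ is an affine scheme. We have equivariant morphisms $N\to M^\Delta\to J$. Lemmas~\ref{lines} and~\ref{bir} give (a), (b), and smoothness of $N_U$ over $U$. All this remains true if we add frames of further vector bundles on $\widetilde M$.

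{\it Step 2. An obstruction theory for $N\to J$.} By an obstruction theory we mean a morphism from a perfect complex of amplitude $[-1,0]$ to the cotangent complex $L$, whose cone has cohomology only in degrees $\leq -2$. All constructions below are equivariant.

Let $\mathfrak M$ be the stack of one-pointed twisted prestable curves of genus zero with an embedding of $\Delta$ in the smooth unmarked locus. It is smooth and equidimensional, see \cite{Ol}. Let $T_{\mathcal Y}$ be the dual of $L_{\mathcal Y}$. As $\mathcal Y$ is a local complete intersection, $T_{\mathcal Y}$ is perfect of amplitude $[0,1]$. Suppose we deform $\varphi$, prescribing the deformations of the curve and of $\varphi|_\Delta$. By \cite[III.2.2]{Il} and \cite[Section~6]{BF} this problem is governed by
\begin{equation}\label{complex}
R\Gamma\left(\mathcal C,\ \varphi^*T_{\mathcal Y}\otimes\mathcal I^{2d+1}\right).
\end{equation}
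The sheaf $\mathcal H^1(\varphi^*T_{\mathcal Y})$ is supported on the preimage of the origin, which is {\it finite} by Lemma~\ref{lines}. Therefore at every geometric point the complex (\ref{complex}) has cohomology only in degrees $0$ and $1$. So the dual of its relative version is an obstruction theory for $M^\Delta\to\mathfrak M\times J$. Since $\mathfrak M$ is smooth and $M^\Delta$ is Deligne--Mumford, the usual extension by $L_{\mathfrak M}$ gives an obstruction theory $\EE'$ for $M^\Delta\to J$. Its rank is
$$\chi(\varphi^*T_{\mathcal Y})+\dim\mathfrak M-(2d+1)\dim X,$$
which is constant because $\mathcal K$ is connected. Over $U$ we have $H^1(\varphi^*T_{\mathcal Y})=0$, so the rank equals $\dim M^\Delta_U-\dim J_U$.

Both $N$ and $M^\Delta$ are smooth over $M$. Hence $L_{N/M^\Delta}$ is a complex of vector bundles in degrees $-1$ and $0$. Equivariant vector bundles on $N$ are projective, so the connecting morphism $L_{N/M^\Delta}[-1]\to L_{M^\Delta/J}|_N$ lifts to $\EE'|_N$. The cone $\EE$ of the lift is an obstruction theory for $N\to J$ of rank $\dim N_U-\dim J_U$.

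{\it Step 3. Equations.} Choose an equivariant closed embedding $N\subset J\times W$ over $J$, with ideal $\mathfrak a$. The morphism $W^*\otimes\mathcal O_N\to L_{N/J}$ lifts to $\EE$, and the cone of the lift is an obstruction theory for the embedding. So this cone is $\mathcal E[1]$, where $\mathcal E$ is a vector bundle with a surjection $\mathcal E\to\mathfrak a/\mathfrak a^2$. The rank of $\mathcal E$ is the codimension of $N_U$ in $J_U\times W$.

Add to $N$ the frames of $\mathcal E$, enlarge $G$ accordingly, and repeat the construction. In the Grothendieck group of equivariant bundles, the class of the new $\EE$ is $[W^*]-[\mathcal E]+[\mathrm{End}\,\mathcal E]$ in terms of the old data. This is now a difference of $G$-modules. Every equivariant bundle is a direct summand of one coming from a $G$-module. So the new $\mathcal E$ satisfies
$$\mathcal E\oplus(R_1\otimes\mathcal O_N)\cong R_2\otimes\mathcal O_N$$
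for some $G$-modules $R_1,R_2$. Replace the new $W$ by $W\oplus R_1^*$, with the additional coordinates vanishing on $N$. Then $\mathcal E=R_2\otimes\mathcal O_N$.

By complete reducibility the map $R_2\to\mathfrak a/\mathfrak a^2$ lifts to an equivariant map $R_2\to\mathfrak a$. Its image generates an ideal $\mathfrak a_0$ with $\mathfrak a=\mathfrak a_0+\mathfrak a^2$. So $N$ is an open and closed subscheme of $\VV(\mathfrak a_0)$. Take an invariant function $h$ equal to $1$ on $N$ and to $0$ on the complement of $N$ in $\VV(\mathfrak a_0)$. Adding one invariant variable $w$ and one equation $wh=1$, we obtain $\sigma$.
\end{proof}

\section{Isolated singularities of nonrigid varieties}

We keep the notation of Section~\ref{limits}. Let $q_s$ be the quadratic part of $f_s$.

\begin{theor}\label{witt}
Suppose $X$ is not rigid. Then for every field extension $\LL\supset\KK$ and every nonzero $\lambda\in\LL^k$ the form $\lambda_1q_1+\ldots+\lambda_kq_k$ has Witt index at least $k$ over $\LL$.
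\end{theor}
\begin{proof}
{\it Step 1. Deforming $N$.} Put $f=(f_1,\ldots,f_k)$ and let $g$ run over the $k$-tuples of polynomials of degree at most two. Consider
$$S=\{(x,g)\mid (f+g)(x)=0\},\qquad \mathcal J=\{(y,g)\mid (f+g)(y)\equiv 0 \bmod t^{2d+1}\}.$$
Solving for the constant terms of $g$, we see that $S$ is an affine space. It contains $X$ as the subscheme $g=0$. The morphism $\mathcal J\to S$ restricts to $J\to X$, and it is smooth over a neighbourhood of $U$.

Extend $\sigma$ to an equivariant morphism $\mathcal J\times W\to W'$. Let $\mathcal N$ be its zero scheme, so that $\mathcal N\times_SX=N$. The points of $\mathcal N$ violating condition (a) of Proposition~\ref{chart} form a closed invariant set disjoint from $N$. Remove it by inverting an invariant function which vanishes on it and equals $1$ on $N$. Now every geometric fibre of $\mathcal N\to\mathcal N\quot G$ is a single orbit. The restriction of $\mathcal N\quot G$ to $X$ is $N\quot G$.

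By (c) and the Jacobian criterion, $\mathcal N\to S$ is smooth at the points of $N_U$. The image of the nonsmooth locus in $\mathcal N\quot G$ is closed and misses $N_U\quot G$. So, in a neighbourhood of the connected set $N_U\quot G$, the quotient $\mathcal N\quot G$ is normal and flat over $S$. Let $\Sigma$ be the irreducible component of $\mathcal N\quot G$ containing this set. By (b) it has dimension $\dim S+e$.

By the flattening theorem \cite[5.2.2]{RG} there is a blowup $S'\to S$ such that the strict transform $\Sigma'\subset\Sigma\times_SS'$ is flat over $S'$. Its nonempty fibres have pure dimension $e$.

{\it Step 2. The degree of the fibres.} For every field $\FF\supset\KK$ homotopy invariance of Chow groups gives
$$\deg\colon\CH_e(\tP_\FF)\cong\CH_0(\PP^e_\FF)\cong\ZZ.$$
This degree is preserved by field extensions and by specialization over discrete valuation rings, see \cite[Section~20.3]{Fu}.

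Let $X'\subset S'$ be the preimage of $X$. By (b), for $s\in X'$ the fibre $\Sigma'_s$ is a closed subscheme of $\tP$ over the residue field of $s$. By flatness $\deg[\Sigma'_s]$ does not change under specialization of $s$. The morphism $S'\to S$ has connected fibres by Zariski's main theorem, so $X'$ is connected. Hence the degree is constant on $X'$. If $s$ lies over $U$, then $\Sigma$ is already flat along the corresponding fibre, and $\Sigma'_s$ is one fibre of $\tP\to\PP^e$. Therefore
\begin{equation}\label{one}
\deg[\Sigma'_s]=1\qquad\text{for all } s\in X'.
\end{equation}

{\it Step 3. An anisotropic deformation.} Suppose that $\sum\lambda_sq_s$ has Witt index $i<k$. After linear changes of the equations and of the coordinates over $\LL$, this form is
$$q_1=u_1v_1+\ldots+u_iv_i+\psi(w),$$
where $(u,v,w,z)$ are groups of coordinates and $\psi$ is anisotropic. Let $\psi'(v,z)$ be a diagonal form whose coefficients are new independent variables, and adjoin these variables to $\LL$. By (Q1) the projective quadric $Q=\VV(\psi+\psi')$ has no $\LL$-points.

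Put $O=\LL[[\tau]]$ and deform the equations as follows:
$$F_1=f_1+\tau^2\psi'(v,z),\qquad F_{s+1}=f_{s+1}+\tau u_s\quad(1\leq s\leq i).$$
The other equations are unchanged. Together with $x=0$ this defines a morphism $\Spec O\to S$, which sends the closed point to $X$. Since $S$ is smooth and $S'\to S$ is proper and birational, the generic point lifts to $S'$ by the Lang--Nishimura lemma. By properness the whole morphism lifts. We get a flat $O$-scheme $\Sigma'_O$, whose special fibre has degree one by (\ref{one}).

Let $V$ be an irreducible component of $\Sigma'_O$. Its geometric generic point determines a $G$-orbit in $\mathcal N$. So it determines, up to rescaling of $t$, a jet
$$y=y_jt^j+y_{j+1}t^{j+1}+\ldots,\qquad y_j\neq 0,\qquad 1\leq j\leq d,$$
which satisfies the deformed equations modulo $t^{2d+1}$. The line spanned by $y_j$ is Galois invariant, hence defined over the function field of $V$. Write $y_j=(u,v,w,z)$. The coefficient of $t^j$ in $F_{s+1}(y)$ is $\tau u_s$, so $u=0$. Then the coefficient of $t^{2j}$ in $F_1(y)$ gives $\psi(w)+\psi'(\tau v,\tau z)=0$. Thus $(w:\tau v:\tau z)$ is a rational map $V\dashrightarrow Q$.

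The closure of its graph in $V\times_\LL Q$ is proper and birational over $V$. So the divisor of $\tau$ on this closure pushes forward to the divisor of $\tau$ on $V$. Sum over all $V$ with their multiplicities in $\Sigma'_O$. We obtain an $e$-cycle on $\tP_\LL\times Q$ whose image in $\tP_\LL$ has degree one. By homotopy invariance its class is the pullback of a zero-cycle on $\PP^e_\LL\times Q$, and this zero-cycle has degree one. Hence $Q$ has a closed point of odd degree, which contradicts (Q2).
\end{proof}

\section{Rigid general arrangement varieties}

From now on $X$ is given by (\ref{main}).

\begin{lem}\label{int}
The scheme $X$ is a geometrically integral complete intersection. If $b=0$ and all $n_i=1$, then it is smooth outside the origin.
\end{lem}
\begin{proof}
We may assume $\KK$ algebraically closed. The monomials define a flat morphism from $X$ to the affine space $P=\{y\mid\sum a_iy_i=b\}$. Any $r-k\geq 2$ of the $y_i$ are coordinates on $P$, so the hyperplanes $y_i=0$ are distinct. Put $d_i=\gcd(l_{i1},\ldots,l_{in_i})$. Ramification along these hyperplanes shows that $\KK(P)[z_1,\ldots,z_r]/(z_i^{d_i}-y_i)$ is a field. The generic fibre of $X\to P$ is a torus over this field, and the first claim follows. In the second case a nonzero point of $X$ has more than $k$ nonzero coordinates, so the Jacobian matrix has rank $k$ there.
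\end{proof}

\begin{de}
Let $I_1$ and $I_2$ be the sets of indices of the linear and of the quadratic monomials. Put
$$E=\KK^k/\langle a_i\mid i\in I_1\rangle,\qquad \kappa=\dim E=\max(0,k-|I_1|),\qquad m=|I_2|.$$
Denoting images in $E$ by a bar, we define the quadratic map
$$q\colon\KK^m\to E,\qquad q(x)=\sum_{i\in I_2}\overline a_ix_i^2.$$
\end{de}

Note that any $\kappa$ of the vectors $\overline a_i$, $i\notin I_1$, are linearly independent. Consider the following condition.
\begin{itemize}
\item[(W)] For every extension $\LL\supset\KK$ and every nonzero $\lambda\in E^*\otimes\LL$ the form $\lambda\circ q$ has Witt index at least $\kappa$ over $\LL$.
\end{itemize}
It implies $m\geq 3\kappa-1$. Indeed, for $\kappa\geq 1$ take a nonzero $\lambda$ which kills $\min(m,\kappa-1)$ of the vectors $\overline a_i$, $i\in I_2$. Then $2\kappa\leq\mathrm{rk}(\lambda\circ q)\leq\max(0,m-\kappa+1)$.

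\begin{prop}\label{nec}
If $X$ is not rigid, then {\rm(W)} holds.
\end{prop}
\begin{proof}
We may assume $\kappa\geq 1$. We start as in \cite[Section~3]{G}. For $j\neq j'$ grade $\KK[X]$ by $\deg T_{ij}=-l_{ij'}$ and $\deg T_{ij'}=l_{ij}$, the other variables having degree zero. By (D3) some nonzero LND $\partial$ is homogeneous for all these gradings. Homogeneous elements of negative degree are divisible by $T_{ij}$, and those of positive degree by $T_{ij'}$. So by (D2) we have $\partial(T_{ij})=0$ if $\deg\partial\leq 0$, and $\partial(T_{ij'})=0$ otherwise. Hence each monomial contains a variable $x_i$ such that $\partial$ kills all its other variables.

These other variables are algebraically independent on $X$, since (\ref{main}) is solvable over $\overline\KK$ for any nonzero values of them. Let $\FF$ be the field they generate. Write $T_i^{l_i}=u_ix_i^{e_i}$ with $u_i\in\FF$. Localizing $\partial$, we see that the $\FF$-variety $\sum a_iu_ix_i^{e_i}=b$ is not rigid.

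Eliminate the variables $x_i$ with $e_i=1$. Their indices lie in $I_1$. So we get a system of the form (\ref{main}) with $k'\geq\kappa$ equations and all exponents at least two. Give the variables weights inversely proportional to $e_i$. By Lemma~\ref{int} the left-hand sides form a regular sequence, so they define the associated graded algebra. By (D3) its spectrum is not rigid, and by Lemma~\ref{int} Theorem~\ref{witt} applies to it.

A nonzero $\lambda\in E^*\otimes\LL$ gives a nontrivial combination of these $k'$ equations. So the form
$$\sum_{e_i=2}\lambda(\overline a_i)u_ix_i^2$$
has Witt index at least $\kappa$ over the field obtained by adjoining to $\LL$ the variables generating $\FF$. The terms with $i\in I_1$ vanish. If $i\notin I_1\cup I_2$ and $e_i=2$, then $u_i$ contains an odd power of a variable which occurs in no other term. By (Q1), deleting such a term does not change the Witt index. For $i\in I_2$ the element $u_i$ is a square. So what remains is isometric to a subform of $\lambda\circ q$, and by (Q1) we may return to the field $\LL$.
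\end{proof}

Now we construct derivations. The construction is a projection from a linear subspace; for two quadrics compare \cite[Proposition~5.1]{KPZ} and \cite{ST}.

Let $\kappa\geq 1$ and suppose $q$ vanishes on a subspace $\Lambda\subset\KK^m$ of dimension $\kappa$. Choose coordinates $(v,w)$ with $\Lambda=\{w=0\}$. Then
$$q(v,w)=B(w)v+q(0,w),$$
where $B(w)$ is a $\kappa\times\kappa$ matrix of linear forms. Put $\delta=\det B(w)$. Let $R$ be the polynomial ring in $w$ and in the variables $T_{ij}$ with $i\notin I_1\cup I_2$.

\begin{lem}\label{det}
In this situation {\rm(W)} holds and $\delta\neq 0$. If a nonzero LND of $R$ kills $\delta$, then $X$ is not rigid.
\end{lem}
\begin{proof}
Take nonzero $v\in\Lambda$ and $\lambda\in E^*$, over any extension of $\KK$. As a vector of the ambient space, $v$ has more than $\kappa$ nonzero coordinates $v_i$, because $q(v)=0$. The functional $\lambda$ kills fewer than $\kappa$ of the $\overline a_i$, $i\in I_2$. Hence the linear form
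\begin{equation}\label{gen}
\lambda(B(w)v)=2\sum_{i\in I_2}\lambda(\overline a_i)v_ix_i
\end{equation}
is nonzero. So the totally isotropic subspace $\Lambda$ meets the radical of $\lambda\circ q$ trivially, and (W) follows.

Suppose $\delta=0$, and let $B(w_0)$ have maximal rank. Take a nonzero $v$ in its kernel and a nonzero $\lambda$ killing its image. Choose $w$ at which (\ref{gen}) does not vanish. Then $B(w_0+\varepsilon w)$ has larger rank for general $\varepsilon$, a contradiction.

Let $Y$ be given by $q(x)+\sum_{i\notin I_1\cup I_2}\overline a_iT_i^{l_i}=\overline b$. It is integral by Lemma~\ref{int}. Solving for $v$, we get $\KK[Y]_\delta=R_\delta$. If $\partial$ is a nonzero LND of $R$ killing $\delta$, then for large $s$ the LND $\delta^s\partial$ of $R_\delta$ preserves $\KK[Y]$. So $Y$ is not rigid. To pass from $Y$ to $X$ we impose the relations $T_i^{l_i/2}=x_i$ for $i\in I_2$, and relations $T_i^{l_i}=h_i$ with suitable $h_i\in\KK[Y]$ for $i\in I_1$. Each of these monomials has an exponent $1$, so Lemma~\ref{susp} applies.
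\end{proof}

\begin{theor}\label{crit}
Let $\KK$ be any field of characteristic zero. Assume that $\kappa\leq 2$ or $r\leq k+4$. Then $X$ is not rigid if and only if $q$ vanishes on a $\kappa$-dimensional subspace of $\KK^m$.
\end{theor}
\begin{proof}
{\it Case $\kappa=0$.} The condition holds trivially. We can solve (\ref{main}) for $k$ linear monomials, so $X$ is not rigid by Lemma~\ref{susp}.

{\it Case $\kappa\geq 3$.} Here $m\leq r-k+\kappa\leq\kappa+4<3\kappa-1$, so (W) fails. By Proposition~\ref{nec} the variety is rigid, and by Lemma~\ref{det} there is no such subspace.

{\it Case $\kappa\in\{1,2\}$.} If $X$ is not rigid, then (W) holds. For $\kappa=1$ it says that $q$ is isotropic. For $\kappa=2$ we apply it to $\lambda=(1,t)$ over $\KK(t)$ and use (Q3).

Conversely, suppose $\Lambda$ exists. By Lemma~\ref{det} it suffices to find a nonzero LND of $R$ killing $\delta$. If $\kappa=1$, then $\delta$ is linear and $R$ has at least $r-k\geq 2$ variables. So a directional derivative kills $\delta$. If $\kappa=2$, then $m\geq 5$ by (W), and $\delta$ is a quadratic form in $m-2\geq 3$ variables. It has a nontrivial zero, because the first row of $B(w)$ has one. So in suitable coordinates either $\delta$ does not involve some variable, or $\delta=w_1w_2+\delta'(w_3,\ldots,w_{m-2})$. In the first case we take a partial derivative, and in the second the LND
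$$w_1\frac{\partial}{\partial w_3}-\frac{\partial\delta'}{\partial w_3}\frac{\partial}{\partial w_2}.$$
Theorem~\ref{crit} follows.
\end{proof}

\begin{theor}\label{closed}
Let $\KK$ be algebraically closed. If $m<3\kappa-1$, then $X$ is rigid. If $m\geq 3\kappa-1$, then $X$ is not rigid in each of the following cases:

1) $\kappa\leq 2$ or $r\leq k+4$;

2) each $a_i$ is proportional to $(1,\alpha_i,\ldots,\alpha_i^{k-1})$, where the $\alpha_i$ are distinct;

3) $m>\kappa(\kappa+3)/2$.
\end{theor}
\begin{proof}
The first claim follows from Proposition~\ref{nec}. Let $m\geq 3\kappa-1$. By Theorem~\ref{crit} we may assume $\kappa\geq 1$. As we saw above, $r\leq k+4$ now forces $\kappa\leq 2$.

In cases 1) and 2) there are a basis of $E$ and distinct $\alpha_i$ such that $\overline a_i$ is proportional to $(1,\alpha_i,\ldots,\alpha_i^{\kappa-1})$ for $i\in I_2$. This is clear for $\kappa\leq 2$. In case 2) it holds because $E^*$ consists of the polynomials of degree less than $k$ which vanish at all $\alpha_i$, $i\in I_1$. Rescaling the $x_i$, we may assume that the components of $q$ are
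$$\sum_{i\in I_2}c_i\alpha_i^sx_i^2\quad(0\leq s<\kappa),\qquad c_i=\prod_{j\in I_2\setminus\{i\}}(\alpha_i-\alpha_j)^{-1}.$$
By Lagrange interpolation $\sum c_i\alpha_i^s=0$ for $0\leq s\leq m-2$. Since $3\kappa-3\leq m-2$, the map $q$ vanishes on
$$\Lambda=\{(P(\alpha_i))_{i\in I_2}\mid P\in\KK[\alpha],\ \deg P<\kappa\}.$$
Together with Theorem~\ref{crit} this settles case 1).

In case 2) we may now assume $\kappa\geq 3$. The forms $h_s=2\sum c_i\alpha_i^sx_i$, $0\leq s\leq 2\kappa-2$, are linearly independent and vanish on $\Lambda$. So we can include them among the coordinates $w$. Then $B=(h_{s+j})_{0\leq s,j<\kappa}$ is a Hankel matrix. Define an LND of $R$ by $\partial(h_s)=sh_{s-1}$, killing the other variables. We have $\partial(B)=AB+BA^{\mathsf T}$, where $A$ has the entries $A_{s,s-1}=s$ and zeros elsewhere. Hence $\partial(\delta)=2\,\mathrm{tr}(A)\,\delta=0$, and Lemma~\ref{det} applies.

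In case 3) we use \cite[Th\'eor\`eme~2.1]{DM}. It implies that any $\kappa$ quadratic forms in $m'$ variables vanish on a common $\kappa$-dimensional subspace if $m'\geq\kappa(\kappa+3)/2$ and $m'\geq 3\kappa-1$. The second inequality follows from the first. Taking $m'=m-1$, we find $\Lambda$ inside a coordinate hyperplane $x_i=0$. By (\ref{gen}) the entries of $B$ do not involve $x_i$. So $\partial/\partial x_i$ induces a nonzero LND of $R$ killing $\delta$, and Lemma~\ref{det} applies again.
\end{proof}

\begin{ex}
Let $r\geq 4$, let all $l_i\geq 2$, and let $\alpha_1,\ldots,\alpha_r\in\CC$ be distinct. The variety
$$
\begin{cases}
x_1^{l_1}+\ldots+x_r^{l_r}=b_1;\\
\alpha_1x_1^{l_1}+\ldots+\alpha_rx_r^{l_r}=b_2
\end{cases}
$$
is rigid if and only if at most four of the exponents equal $2$.
\end{ex}

\begin{ex}
Let $\KK=\QQ$ and $c\neq 0$. The trinomial hypersurface $\VV(x^2t^4-cy^2+z^3)$ is not rigid exactly when $c$ is a square. The hypersurface $\VV(x^2+y^2-cz^2+w^3)$ is not rigid exactly when $c$ is a sum of two squares.
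\end{ex}

\begin{re}
For $\kappa\leq 2$ the quadratic forms need not be diagonal, since smoothness also ensures that $\lambda(B(w)v)$ is a nonzero linear form. So Theorem~\ref{witt} and the arguments above give the following over any $\KK$. The affine cone over a smooth quadric of positive dimension is not rigid if and only if the quadric has a $\KK$-point. The affine cone over a smooth intersection of two quadrics of dimension at least two is not rigid if and only if the intersection contains a line defined over $\KK$.
\end{re}

\section{Dependence on the coefficients}

We show that the numerical criterion of Theorem~\ref{closed} does not extend to all systems. We write $\langle c_1,\ldots,c_s\rangle$ for the form $\sum c_ix_i^2$, and $\sim$ for Witt equivalence. For residues of quadratic forms see \cite[Chapter~VI]{Lam}.

\begin{lem}\label{six}
For very general linear forms $\ell_1,\ldots,\ell_6$ in $\lambda_1,\lambda_2,\lambda_3$ the form $\langle\ell_1,\ldots,\ell_6\rangle$ has Witt index at most one over $\CC(\lambda_1,\lambda_2,\lambda_3)$.
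\end{lem}
\begin{proof}
Put $D=\ell_1\ldots\ell_6$. Let $Y$ be the double plane $w^2=D$, and let $R_i\subset Y$ be the ramification line over $\ell_i=0$. The surface $Y$ has $15$ nodes, and its minimal resolution is a K3 surface of Picard number $16$, see \cite[Section~5]{Kl}. So $\mathrm{Cl}(Y)$ has rank one. The curve $R_1$ has degree one, so it generates this group modulo torsion. Further, $Y$ is the quotient of the simply connected surface $\{x_i^2=\ell_i\}\subset\PP^5$ by the group of even sign changes, which acts freely in codimension one. Hence the torsion of $\mathrm{Cl}(Y)$ is the character group of this group, and is generated by the classes $R_i-R_j$. Thus the $R_i$ generate $\mathrm{Cl}(Y)$.

Suppose the Witt index is at least two. After division by $\ell_6$ the form is defined over $\CC(\PP^2)$, where it has the same index by (Q1). Comparing discriminants, we get
\begin{equation}\label{bin}
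\langle\ell_1,\ldots,\ell_6\rangle\sim P\langle 1,D\rangle
\end{equation}
with a squarefree homogeneous polynomial $P$ of odd degree.

Let $p$ be a prime factor of $P$ not dividing $D$. The second residue of (\ref{bin}) at $p$ shows that $D$ is a square in the residue field. So the curve $p=0$ splits in $Y$. One component of its preimage is linearly equivalent to some $\sum\nu_iR_i$. Taking norms, we see that $p/\prod\ell_i^{\nu_i}$ has degree zero and is a value of $\langle 1,D\rangle$. Multiplication by a nonzero value preserves this form up to isometry. So in (\ref{bin}) we can replace the factor $p$ by $\prod\ell_i^{\nu_i}$.

Thus we may assume that the right-hand side of (\ref{bin}) is $\langle\prod_{i\in I}\ell_i,\prod_{i\notin I}\ell_i\rangle$ with $|I|\geq 3$. Take $j\in I$. The second residue at $\ell_j$ shows that $\prod_{i\in I\setminus\{j\}}\ell_i$ is a square modulo $\ell_j$. This is impossible, since no three of the lines are concurrent.
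\end{proof}

\begin{prop}\label{dep}
Let $k\geq 3$, $r=3k-1$, and let all monomials be quadratic, so that $\kappa=k$ and $m=3\kappa-1$. If the coordinates of $a_1,\ldots,a_r\in\CC^k$ are algebraically independent over $\QQ$, then $X$ is rigid.
\end{prop}
\begin{proof}
Otherwise, by Proposition~\ref{nec}, the form $\langle\lambda(a_1),\ldots,\lambda(a_r)\rangle$ vanishes on a $k$-dimensional subspace over $\CC(\lambda_1,\ldots,\lambda_k)$. By the Nullstellensatz such a subspace exists over $\overline{\QQ(a)}(\lambda)$. We can regard the coordinates of the $a_i$ as indeterminates and specialize them to arbitrary complex numbers. Since the Grassmannian is proper, the subspace specializes too. So every diagonal form whose entries are $3k-1$ nonzero linear forms in $\lambda$ has Witt index at least $k$ over $\CC(\lambda)$.

Now take $\ell_i$ as in Lemma~\ref{six} and consider
$$\langle\ell_1,\ldots,\ell_6\rangle\perp\langle\lambda_1,\lambda_1\rangle\perp\langle\lambda_4,\lambda_4,\lambda_4\rangle\perp\ldots\perp\langle\lambda_k,\lambda_k,\lambda_k\rangle.$$
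It has dimension $3k-1$. By Lemma~\ref{six} and (Q1) its anisotropic part has dimension at least $4+(k-3)$. So its Witt index is at most $k-1$, a contradiction.
\end{proof}

By Theorem~\ref{closed}, the same monomials with Vandermonde coefficients give a nonrigid variety. For $k=3$ we have $r=k+5$. So neither bound in case 1) of Theorem~\ref{closed} can be raised. These examples do not contradict the criterion of Theorem~\ref{crit}, and the following question is left open.

\begin{quest}
Is it true for all $\kappa$ that $X$ is not rigid if and only if $q$ vanishes on a $\kappa$-dimensional subspace of $\KK^m$?
\end{quest}

\begin{thebibliography}{AGOT}

\bibitem[ACW]{ACW} D.~Abramovich, C.~Cadman, and J.~Wise. Relative and orbifold Gromov--Witten invariants. Algebr. Geom. 4 (2017).

\bibitem[AGOT]{AGOT} D.~Abramovich, T.~Graber, M.~Olsson, and H.-H.~Tseng. On the global quotient structure of the space of twisted stable maps to a quotient stack. J. Algebraic Geom. 16 (2007); arXiv:math/0502253.

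\bibitem[AV]{AV} D.~Abramovich and A.~Vistoli. Compactifying the space of stable maps. J. Amer. Math. Soc. 15 (2002).

\bibitem[Am]{Am} M.~Amer. Quadratische Formen \"uber Funktionenk\"orpern. Dissertation, Mainz, 1976.

\bibitem[Ar]{Ar} I.~Arzhantsev. On rigidity of factorial trinomial hypersurfaces. Internat. J. Algebra Comput. 26 (2016).

\bibitem[BF]{BF} K.~Behrend and B.~Fantechi. The intrinsic normal cone. Invent. Math. 128 (1997).

\bibitem[Ca]{Ca} C.~Cadman. Using stacks to impose tangency conditions on curves. Amer. J. Math. 129 (2007).

\bibitem[CPW]{CPW} I.~Cheltsov, J.~Park, and J.~Won. Affine cones over smooth cubic surfaces. J. Eur. Math. Soc. 18 (2016).

\bibitem[Ch]{Ch} M.~Chitayat. A survey on Pham--Brieskorn varieties. arXiv:2609.20149.

\bibitem[CD]{CD} M.~Chitayat and A.~Dubouloz. The rigid Pham--Brieskorn threefolds. arXiv:2312.07587.

\bibitem[DM]{DM} O.~Debarre and L.~Manivel. Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete. Math. Ann. 312 (1998).

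\bibitem[EGS]{EGS} P.~Evdokimova, S.~Gaifullin, and A.~Shafarevich. Rigid trinomial varieties. arXiv:2307.06672.

\bibitem[FZ]{FZ} H.~Flenner and M.~Zaidenberg. Rational curves and rational singularities. Math. Z. 244 (2003).

\bibitem[Fr]{Fr} G.~Freudenburg. Algebraic Theory of Locally Nilpotent Derivations. 2nd ed., Springer, 2017.

\bibitem[Fu]{Fu} W.~Fulton. Intersection Theory. 2nd ed., Springer, 1998.

\bibitem[G]{G} S.~Gaifullin. On rigidity of trinomial hypersurfaces and factorial trinomial varieties. arXiv:1902.06136.

\bibitem[HHW]{HHW} J.~Hausen, C.~Hische, and M.~Wrobel. On torus actions of higher complexity. arXiv:1802.00417.

\bibitem[Il]{Il} L.~Illusie. Complexe cotangent et d\'eformations I. Lecture Notes in Math. 239, Springer, 1971.

\bibitem[Jo]{Jo} J.-P.~Jouanolou. Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique. In: Lecture Notes in Math. 341, Springer, 1973.

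\bibitem[KZ]{KZ} S.~Kaliman and M.~Zaidenberg. Miyanishi's characterization of the affine 3-space does not hold in higher dimensions. Ann. Inst. Fourier 50 (2000).

\bibitem[KPZ]{KPZ} T.~Kishimoto, Yu.~Prokhorov, and M.~Zaidenberg. Group actions on affine cones. arXiv:0905.4647.

\bibitem[Kl]{Kl} R.~Kloosterman. Classification of all Jacobian elliptic fibrations on certain K3 surfaces. arXiv:math/0502070.

\bibitem[Lam]{Lam} T.~Y.~Lam. Introduction to Quadratic Forms over Fields. Amer. Math. Soc., 2005.

\bibitem[Ol]{Ol} M.~Olsson. (Log) twisted curves. Compos. Math. 143 (2007).

\bibitem[RG]{RG} M.~Raynaud and L.~Gruson. Crit\`eres de platitude et de projectivit\'e. Invent. Math. 13 (1971).

\bibitem[ST]{ST} K.~Shakhmatov and H.~L.~Truong. Flexibility of affine cones over a smooth complete intersection of two quadrics. arXiv:2512.05219.

\end{thebibliography}
\end{document}
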